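\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\Id}{\mathrm{Id}}
\newtheorem{theo}{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\begin{document}
\title{An index for pairs of orbits and the polygons that are rotation sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using a winding number between pairs of orbits, we prove that a convex polygon is the rotation set of a torus homeomorphism if and only if each edge has a rational end-point or lies on a rational line. We also determine which segments are rotation sets. Almost every segment is one, and almost no triangle is.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}
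\section{Description of the results}

\subsection{Rotation sets}

An orientation preserving homeomorphism of the circle has a rotation number, and every number occurs. On the torus $\T^2=\R^2/\Z^2$, different orbits may travel at different velocities. Let $\cH$ be the group of homeomorphisms of $\R^2$ that commute with the integer translations; these are the lifts of the torus homeomorphisms isotopic to the identity. The \emph{rotation set} $\rho(F)$ of $F\in\cH$ is the set of limits of sequences
$$(F^{n_i}(x_i)-x_i)/n_i,\qquad x_i\in\R^2,\quad n_i\to+\infty .$$
Misiurewicz and Ziemian proved that it is compact and convex, and that each extreme point is the rotation vector of an ergodic measure (\cite{MZ}).

Which compact convex sets are rotation sets? Kwapisz realized all polygons with rational vertices (\cite{Kw92}), and Passeggi showed that the generic rotation set is of this kind (\cite{Pa}). Irrational extreme points appear in the examples of \cite{Kw95,BCH}, where they are limits of other extreme points. The first restriction came from Brouwer theory.

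\begin{theo*}[Le Calvez--Tal, \cite{LT}, Theorems C and D] Let $F\in\cH$.
\begin{enumerate}
\item No segment of irrational slope in the boundary of $\rho(F)$ has a point of $\Q^2$ in its relative interior.
\item If $\rho(F)$ has non-empty interior, the distance from $F^n(x)-x$ to $n\rho(F)$ is bounded independently of $x\in\R^2$ and $n\geq0$.
\end{enumerate}
\end{theo*}

See \cite{GT} for a recent account of the question. In this paper we answer it for all convex sets with finitely many extreme points.

The answer involves three kinds of affine lines. A line is \emph{rational} if it contains two rational points, that is, two points of $\Q^2$. It is \emph{totally irrational} if it has irrational slope and no rational point. The remaining lines are \emph{semi-rational}: they contain exactly one rational point of the projective plane, possibly at infinity.

\subsection{Polygons}

\begin{theo}\label{t.polygon}
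For a convex polygon $P$ with non-empty interior, the following are equivalent:
\begin{enumerate}
\item $P=\rho(F)$ for some $F\in\cH$;
\item $P=\rho(F)$ for some $C^1$ diffeomorphism $F\in\cH$;
\item every edge of $P$ has a rational end-point or lies on a rational line.
\end{enumerate}
\end{theo}

For instance, every triangle with two rational vertices is a rotation set, whatever the third vertex. A triangle with exactly one rational vertex is a rotation set if and only if the opposite side lies on a rational line. A triangle with no rational vertex never is. To our knowledge, no polygon with an irrational vertex had been realized before.

The diffeomorphisms are constructed in section~\ref{s.polygon}. The necessity of condition~3 is a special case of the next theorem, proved in section~\ref{s.corners}. A \emph{corner} of a convex set is a boundary point with more than one supporting line.

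\begin{theo}\label{t.corners}
Assume that $\rho(F)$ has non-empty interior, and that its boundary contains a segment joining two distinct corners. Then this segment has a rational end-point or lies on a rational line.
\end{theo}

\subsection{Segments}

Franks and Misiurewicz conjectured that a segment which is a rotation set has a rational end-point or lies on a rational line (\cite{FM}). By Theorem~\ref{t.polygon}, this is exactly the right condition for the edges of a polygon. For segments it is not: Avila has announced a smooth counter-example (unpublished, see \cite{KPS}). We show that among homeomorphisms the conjecture fails for \emph{every} segment of \emph{every} totally irrational line, and only for those.

\begin{theo}\label{t.segment}
A segment of positive length is the rotation set of an element of $\cH$ if and only if it has a rational end-point, or lies on a rational line, or lies on a totally irrational line.
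\end{theo}

The examples are built in section~\ref{s.segment}; we do not claim that they can be made differentiable. Section~\ref{s.semi} completes the list by excluding the other segments. For those of rational slope, this was done by Koropecki, Passeggi and Sambarino for extensions of irrational rotations (\cite{KPS}), and by Passeggi and Sambarino under a bounded deviation hypothesis (\cite{PS}). The statement for diffeomorphisms appears in \cite{Kw02}, but a flaw in its proof is reported in \cite{KPS}.

\subsection{The role of the index}

Le Roux (\cite{LR}) used Handel's homotopy Brouwer theory (\cite{Han}) to attach an index in $\frac12\Z$ to two orbits of a Brouwer homeomorphism. Our obstructions also come from a half-integer attached to two orbits. It is a different number: we follow the vector joining one orbit to the other, as for the linking numbers of \cite{GG}, rather than the vector joining a point to its image. From \cite{LR} we borrow the idea of working up to homotopy relative to two orbits, and the use of the centralizer of a translation to prove invariance.

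When two orbits have distinct rotation vectors, the index records on which side one passes the other. It is locally constant on sets of large measure. Along an edge of the rotation set, it is also given by the sign of a difference of two measurable ``heights''. These two facts are incompatible when both heights have absolutely continuous distributions.

\section{The index}

\subsection{Definition}

Fix $F\in\cH$ and let $f$ be the induced map of $\T^2$. The group $G=\Z^2\times\Z$ acts on the plane: for $g=(p,q)$ we let $gx=F^q(x)+p$. For $v\in\R^2$, consider the $G$-invariant Borel set
$$X_v=\{x : (F^n(x)-x)/n\to v\text{ as } n\to\pm\infty\}.$$
An \emph{invariant measure} will be the lift to $\R^2$ of a non-zero finite $f$-invariant measure. If $v$ is an extreme point of $\rho(F)$, then $X_v$ carries an ergodic invariant measure, by \cite{MZ} and Birkhoff's theorem.

The group $\cH$ is arcwise connected and simply connected (\cite{Ham}). Choose a path $(F_t)_{t\in\R}$ in $\cH$ with $F_0=\Id$ and $F_{t+1}=F_tF$. Let $v\neq w$, $x\in X_v$ and $y\in X_w$. The \emph{relative path}
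$$z(t)=F_t(x)-F_t(y)$$
avoids $\Z^2$, and $z(t)/t\to v-w$ as $t\to\pm\infty$. The \emph{index}
$$I(x,y)\in\tfrac12+\Z$$
is the total angular variation of $z$, counted in turns. It does not depend on the choice of $(F_t)$, and $I(gx,gy)=I(x,y)$ for $g\in G$.

\subsection{Heights}\label{s.heights}

Let $\lambda$ be a positive multiple of the linear form $\xi\mapsto\det(\xi,v-w)$, and $c=\lambda(v)=\lambda(w)$. Define a morphism $h:G\to\R$ by
$$h(p,q)=\lambda(p)+qc .$$
Its kernel has rank $2$, $1$ or $0$ according as the line $L$ through $v$ and $w$ is rational, semi-rational or totally irrational. So $h(G)$ is dense in $\R$ unless $L$ is rational.

Let $\mu,\nu$ be invariant measures carried by $X_v,X_w$. A \emph{height} for $\mu$ is a real Borel function $H$ such that $H(gx)=H(x)+h(g)$ for all $g$ and $\mu$-almost all $x$. Two heights $H,H'$ for $\mu,\nu$ \emph{govern the index} if, for $\mu\times\nu$-almost every $(x,y)$,
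$$H(x)>H'(y)\Rightarrow I(x,y)=\tfrac12,\qquad H(x)<H'(y)\Rightarrow I(x,y)=-\tfrac12 .$$

\begin{lemm}\label{l.singular}
Assume that $L$ is not rational and that $H,H'$ govern the index. Then $H_*\mu$ and $H'_*\nu$ are not both absolutely continuous with respect to Lebesgue measure.
\end{lemm}

\begin{proof}
Assume they are. Egorov's theorem gives compact sets $K\subset X_v$ and $K'\subset X_w$, of positive measure, on which the limits defining $X_v$ and $X_w$ are uniform. Replacing $K$ by $gK$ preserves these properties and translates $H_*(\mu|_K)$ by $h(g)$. Since $h(G)$ is dense, Steinhaus's theorem lets us assume that $H_*(\mu|_K)$ and $H'_*(\nu|_{K'})$ are not mutually singular.

There is $N$ such that $|z(t)/t-(v-w)|<|v-w|/2$ for all $|t|\ge N$ and all pairs in $K\times K'$. Thus $I$ is continuous on $K\times K'$. We may therefore cut $K$ and $K'$ into finitely many Borel sets $K_i$, $K'_j$ so that $I$ is constant on each $K_i\times K'_j$. For some $i,j$, the densities of $H_*(\mu|_{K_i})$ and $H'_*(\nu|_{K'_j})$ are both positive on a common set of positive Lebesgue measure. Then each of the inequalities $H(x)>H'(y)$ and $H(x)<H'(y)$ holds on a subset of $K_i\times K'_j$ of positive measure. This is a contradiction.
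\end{proof}

\section{Edges between two corners}\label{s.corners}

In this section we prove Theorem~\ref{t.corners}. Let $[v,w]$ be the segment. Exchanging $v$ and $w$ if necessary, we have $\lambda\le c$ on $\rho(F)$. Corners are extreme points, so $X_v$ and $X_w$ carry invariant measures $\mu$ and $\nu$.

\subsection{Construction of a height}

We saturate half-planes under the dynamics, in the spirit of \cite{Ja,KP}. For $t\in\R$ let
$$V_t=\bigcup_{n\ge0}F^n\big(\{\lambda<t-nc\}\big).$$
This open set is connected, since each term is connected and meets the first one. Let $U_t$ be the union of the closed discs bounded by Jordan curves in $V_t$. It is open, connected and simply connected: its complement in the sphere is the component of the complement of $V_t$ that contains $\infty$. By the second part of the theorem of Le Calvez and Tal, there is a constant $M$ such that
$$\{\lambda<t\}\subset U_t\subset\{\lambda<t+M\}.$$
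Moreover $U_t=\bigcup_{s<t}U_s$, $F(U_t)\subset U_{t+c}$, and $U_t+p=U_{t+\lambda(p)}$ for $p\in\Z^2$. Let $H(x)=\inf\{t:x\in U_t\}$. Then $U_t=\{H<t\}$ and
$$\lambda-M\le H\le\lambda,\qquad H(x+p)=H(x)+\lambda(p),\qquad H\circ F\le H+c .$$
The function $H\circ F-H-c$ is defined on the torus and is non-positive. Its integral for $\mu$ and for $\nu$ vanishes, because $H-\lambda$ is bounded and $\lambda(v)=\lambda(w)=c$. Hence $H$ is a height for both measures.

\begin{prop}\label{p.govern}
The pair of heights $(H,H)$ governs the index.
\end{prop}

\begin{proof}
For $k\ge1$, let $r_k(x)$ be the infimum of the diameters of the paths in $U_{H(x)+1/k}$ that join $x$ to $\{\lambda<H(x)\}$. This is a finite Borel function on the torus. By Poincar\'e recurrence, almost every $x$, for $\mu$ or $\nu$, has the following property: for every $k$, the numbers $r_k(F^nx)$ are bounded along some sequence $n\to+\infty$ and along some sequence $n\to-\infty$.

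Take two such points $x\in X_v$ and $y\in X_w$, with $H$ increasing by exactly $c$ at each step of their orbits $(x_n)$ and $(y_n)$. Suppose that $H(x)+1/k<H(y)$. We measure arguments in turns, with $v-w$ at argument $1/4$. The vectors on which $\lambda$ is negative then have arguments in $(1/4,3/4)$.

The set $W_n=U_{H(y_n)}$ contains $x_n$ but not $y_n$, and $F(W_n)\subset W_{n+1}$. Since $W_n$ is simply connected, the argument of $\xi-y_n$ has a continuous determination $\theta_n(\xi)$ on $W_n$. We normalize it to take values in $(1/4,3/4)$ on the half-plane $D_n=\{\lambda<H(y_n)\}$.

For $\xi\in W_n$, the number $\theta_{n+1}(F\xi)-\theta_n(\xi)$ is the angular variation of $F_t(\xi)-F_t(y_n)$ over $t\in[0,1]$. Indeed, both quantities are continuous in $\xi$, they agree modulo $1$, and they are equal when $\lambda(\xi)$ is very negative. So the angular variation of $z$ between times $m$ and $n$ is $\theta_n(x_n)-\theta_m(x_m)$.

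Along the two sequences given by recurrence, $x_n$ is joined to $D_n$ inside $W_n$ by a path of bounded diameter, while $|x_n-y_n|\to\infty$. Thus the distance from $\theta_n(x_n)$ to $[1/4,3/4]$ tends to zero. Since $(x_n-y_n)/n\to v-w$, the limit of $\theta_n(x_n)$ is $1/4$ along the first sequence and $3/4$ along the second. Hence $I(x,y)=-1/2$.

If $H(x)>H(y)$, the same reasoning applies to the vector $y_n-x_n$. Its argument goes from $1/4$ to $3/4$, and $I(x,y)=1/2$.
\end{proof}

\subsection{The height at a corner}

\begin{proof}[Proof of Theorem~\ref{t.corners}]
Assume that $L$ is not rational and that neither $v$ nor $w$ is rational. Since $v$ is a corner, there is a linear form $\lambda'$, independent of $\lambda$, whose maximum on $\rho(F)$ is attained at $v$. The construction above, applied to $\lambda'$, gives a function $H'$. Define $\Pi:\R^2\to\R^2$ by $\lambda\circ\Pi=H$ and $\lambda'\circ\Pi=H'$. Then $\Pi-\Id$ is bounded and, $\mu$-almost everywhere,
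$$\Pi(F^q(x)+p)=\Pi(x)+qv+p .$$
Thus $\Pi_*\mu$ is locally finite and invariant under the closure $S$ of $\Z^2+\Z v$.

As $v\notin\Q^2$, the closed group $S$ is not discrete, so it contains a line $\R d$. We can choose $d$ with $\lambda(d)\neq0$. Indeed, if $S$ contains $\ker\lambda$, then $\lambda(S)$ is closed and contains the dense group $h(G)$, so that $S=\R^2$. By Fubini's theorem, a locally finite measure invariant under $\R d$ gives no mass to $\lambda^{-1}(N)$ when $N$ is Lebesgue negligible. Hence $H_*\mu=\lambda_*\Pi_*\mu$ is absolutely continuous.

The same argument at $w$ shows that $H_*\nu$ is absolutely continuous. This contradicts Proposition~\ref{p.govern} and Lemma~\ref{l.singular}.
\end{proof}

\section{Construction of polygons}\label{s.polygon}

We finish the proof of Theorem~\ref{t.polygon} by showing that 3 implies 2. We build a flow in space-time $\R^3$, with one foliation for each edge, whose leaves the flow may cross in one direction only. Denjoy maps were already used by Kwapisz to produce irrational extreme points (\cite{Kw95}). The following lemma is proved in Appendix~\ref{a.denjoy}.

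\begin{lemm}\label{l.denjoy}
Let $\ell\ne0$ be a linear form on $\R^3$ that vanishes on some non-zero integer vector, and let $\eta>0$. There exist a $\Z^3$-periodic $C^1$ one-form $\omega$ with $|\omega-\ell|<\eta$, defining a foliation, and a non-empty closed $\Z^3$-invariant union of leaves $\Lambda$, with the following properties.
\begin{enumerate}
\item The form $\omega$ vanishes on $\Z^3\cap\ker\ell$, and $\omega=\ell$ if this group has rank two.
\item Each leaf has an equation $\ell=\varphi$, where $\varphi:\R^3\to\R$ is $\eta$-Lipschitz.
\item There is $B$ such that $\ell$ increases by at most $B$ along any $C^1$ path $\gamma$ with $\omega(\dot\gamma)\le0$.
\item As $r\to0$, the set $\Lambda\cap[0,1]^3$ is covered by the $r$-neighbourhoods of $O(r^{-1/5})$ leaves.
\end{enumerate}
\end{lemm}

Let $P$ satisfy condition 3, with vertices $v_1,\dots,v_m$ in cyclic order. Write $P=\bigcap_i\{\lambda_i\le c_i\}$, with $\lambda_i=c_i$ on the edge $[v_i,v_{i+1}]$, and let $\ell_i(x,t)=\lambda_i(x)-c_it$. The line of each edge contains a rational point. So the lemma applies to $\ell_i$ and gives $\omega_i$ and $\Lambda_i$. The number $\eta$ is chosen small, depending only on $P$.

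To each vertex we attach a closed $\Z^3$-invariant set:
$$M_i=\R(v_i,1)+\Z^3\ \text{ if } v_i\in\Q^2,\qquad M_i=\Lambda_{i-1}\cap\Lambda_i\ \text{ otherwise}.$$
Consider two leaves $\{\ell_{i-1}=\varphi\}$ and $\{\ell_i=\varphi'\}$. As $\eta$ is small, for each $t$ the map $x\mapsto(\ell_{i-1}-\varphi,\ell_i-\varphi')(x,t)$ is a bi-Lipschitz homeomorphism of $\R^2$, with uniform constants. So the two leaves meet along a Lipschitz graph over the $t$-axis, and a point $r$-close to both leaves is $O(r)$-close to this graph. Hence $M_i$ is non-empty and, modulo $\Z^3$, is covered by $O(r^{-7/5})$ balls of radius $r$.

Consequently the difference set $M_i-M_j$ is covered modulo $\Z^3$ by $O(r^{-14/5})$ balls of radius $2r$, and has zero volume. We can therefore choose vectors $\xi_i\in\R^3$ such that \emph{the sets $M_i+\xi_i$ are pairwise disjoint}.

Now we translate the forms accordingly. If an edge lies on a rational line, its form is constant and is unchanged by translations. Otherwise, by condition 3, the edge has exactly one non-rational end-point $v_j$, and we translate its form by $\xi_j$. We keep the notation $\omega_i$ for the new forms.

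Define periodic $C^1$ vector fields $Y_i$ by
$$dt(Y_i)=1,\qquad \omega_{i-1}(Y_i)=\omega_i(Y_i)=0 .$$
Since $\eta$ is small, $Y_i$ is close to $(v_i,1)$, and $\omega_j(Y_i)<0$ for $j\neq i-1,i$. The flow of $Y_i$ preserves $M_i+\xi_i$. For a rational vertex this is because $Y_i=(v_i,1)$, by the first point of the lemma. For another vertex it is because $\Lambda_{i-1}+\xi_i$ and $\Lambda_i+\xi_i$ are unions of leaves of the two new foliations.

Let $(\chi_i)$ be a smooth periodic partition of unity with $\chi_i=1$ on $M_i+\xi_i$, and let $Y=\sum\chi_iY_i$. Its flow from $\{t=0\}$ to $\{t=1\}$ is a $C^1$ diffeomorphism $F\in\cH$. We have $\omega_j(Y)\le0$ for every $j$. So $\lambda_j(F^n(x)-x)-nc_j$ is bounded above for $n\geq 0$, and $\rho(F)\subset P$.

Conversely, an orbit of $Y_i$ in $M_i+\xi_i$ is an orbit of $Y$. The third point of the lemma, applied in both time directions, shows that $\ell_{i-1}$ and $\ell_i$ are bounded along it. Hence $v_i\in\rho(F)$. By convexity $\rho(F)=P$. \qed

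\section{Construction of segments}\label{s.segment}

\subsection{The classical cases}

These examples are well known (see \cite{FM}). Up to the action of $GL_2(\Z)$, a segment on a rational line is $\{p/q\}\times[a,b]$. It is the rotation set of $(x_1,x_2)\mapsto(x_1+p/q,x_2+\varphi(x_1))$, where $\varphi$ is continuous and $1/q$-periodic with range $[a,b]$.

Next let $r\in\frac1q\Z^2$, $e\ne0$ and $\varphi(x)=\kappa\, d(x,\frac1q\Z^2)$ with $\kappa>0$. The flow of $\varphi e$ has fixed points and preserves the measure $dx/\varphi$, which is finite on the torus. So its time one map has rotation set $[0,se]$, where $s$ is positive and proportional to $\kappa$. This map commutes with the translation by $r$, and their composition has rotation set $[r,r+se]$.

\subsection{Totally irrational lines}

Let $w+\R e$ be a totally irrational line, with $|e|=1$, and let $a<b$. We want to realize $w+[a,b]e$.

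In this subsection a \emph{leaf} is a line parallel to $e$, ordered by $e$. A map has \emph{type} $k\in\Z$ if it has the form $x\mapsto x+kw+\varphi(x)e$, with $\varphi$ continuous and $\Z^2$-periodic, and is strictly increasing on each leaf. These maps form a subgroup of $\cH$. Maps of the same type are compared pointwise, and $A<B$ means strict inequality everywhere. The order is preserved by composition on either side and reversed by inversion. Each type is stable under finite minima and maxima.

Let $R_s(x)=x+w+se$. For $A$ of type $1$, write $\rho(A)=w+[\rho_-(A),\rho_+(A)]e$. The numbers $\rho_\pm(A)$ are non-decreasing in $A$, and invariant under conjugacy by maps of type $0$. Moreover
\begin{equation}\label{e.open}
\rho_+(A)<s\iff A^N<R_s^N\text{ for some }N\ge1,
\end{equation}
and then the inequality holds for all large $N$. In particular this condition is open for the uniform norm. The same is true of the condition $\rho_-(A)>s$.

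\begin{lemm}\label{l.between}
Let $A\le B$ be of type $1$, with $\rho_+(A)<c<\rho_-(B)$. There is $u$ of type $0$ such that $A\le u^{-1}R_cu\le B$.
\end{lemm}

\begin{proof}
Let $u$ be the minimum of all the maps $R_c^{-k}B^k$ and $R_c^kA^{-k}$, $k\ge0$. For large $k$ both are greater than the identity, which is the term $k=0$. So this is a finite minimum and $u$ has type $0$. We have $R_c^{-k}B^kB\ge R_cu$ for $k\ge0$, and $R_c^kA^{-k}B\ge R_c^kA^{-k+1}\ge R_cu$ for $k\ge1$. Thus $uB\ge R_cu$. In the same way, $A^{-1}\ge B^{-1}$ gives $uA^{-1}\ge R_c^{-1}u$. These are the two required inequalities.
\end{proof}

A \emph{bracket} is a pair $A<B$ of type $1$ with $\rho_+(A)<a$ and $\rho_-(B)>b$; for example $(R_{a-1},R_{b+1})$. A bracket $(A',B')$ \emph{refines} $(A,B)$ if $A\le A'$ and $B'\le B$.

\begin{lemm}\label{l.refine}
For every $\varepsilon>0$, every bracket has a refinement $(A',B')$ with $\|B'-A'\|\le\varepsilon$ and $\rho_+(B')\le b+\varepsilon$.
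\end{lemm}

\begin{proof}
Choose $c$ with $b<c<\min(b+\varepsilon,\rho_-(B))$. Apply Lemma~\ref{l.between} to $A+\delta e$ and $B$, with $\delta>0$ small, and conjugate by $u$. We may thus assume $A<R_c\le B$. Since $u^{-1}$ is uniformly continuous, it suffices to find, for each small $\kappa>0$, a refinement with $B'=A'+\kappa e\le R_c$.

Take $\kappa<c-b$ small enough, and $M>\kappa$ large enough, so that
$$R_{c-M}\le A\le R_{c-2\kappa}.$$
Also fix $a'<a$ and $N\geq1$ with $A^N\le R_{a'}^N$.

The group $\{(\langle m,e\rangle,\langle m,w\rangle+n):m\in\Z^2,\ n\in\Z\}$ is dense in $\R^2$. Otherwise, by Kronecker's theorem, there would be $(s,t)\ne(0,0)$ with $t\in\Z$ and $se+tw\in\Z^2$, and the line would not be totally irrational. Hence there are arbitrarily large real numbers $D$ for which we can find $m\in\Z^2$ and $c'\in(c-\kappa,c)$ with
$$\langle m,e\rangle=1/D,\qquad \langle m,w+c'e\rangle\in\Z .$$
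The function $\sigma(x)=D\langle m,x\rangle\in\R/D\Z$ is $\Z^2$-periodic and $R_{c'}$-invariant, and $\sigma(x+se)=\sigma(x)+s$. Thus $\{\sigma=0\}$ is an $R_{c'}$-invariant set that meets each leaf at points a distance $D$ apart. We modify $A$ only near these points.

Let $\psi$ be the continuous function on $\R/D\Z$ that equals $\kappa$ at $0$, equals $M$ on $[M,D-\kappa]$, and is affine on $[-\kappa,0]$ and on $[0,M]$. Its slopes are less than $1$, so
$$E(x)=R_{c'}(x)-\psi(\sigma(x))e$$
has type $1$. Put
$$A'=\max(A,E),\qquad B'=A'+\kappa e .$$
Then $R_{c'-M}\le A\le A'\le R_{c'-\kappa}$, so $B'\le R_{c'}\le B$. On $\{\sigma=0\}$ we have $B'=R_{c'}$. By monotonicity along the leaves, $\|B'^n-R_{c'}^n\|\le D$ for all $n$. Thus $\rho_\pm(B')=c'>b$.

It remains to bound $\rho_+(A')$. Along an orbit of $A'$, the function $\sigma$ decreases at each step by an amount between $\kappa$ and $M$. Furthermore $A'=A$ unless $\sigma\in(-\kappa,M)$ modulo $D$. So among $n$ consecutive steps, at most $(nM/D+2)(M/\kappa+2)$ are not steps of $A$. Cutting the orbit into blocks of length $N$, we get
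$$\rho_+(A')\le a'+(c-a')\,N\,(M/\kappa+2)\,M/D ,$$
which is less than $a$ when $D$ is large.
\end{proof}

If $(A,B)$ is a bracket, then $(B^{-1},A^{-1})$ is a bracket for the segment $-w+[-b,-a]e$. We apply Lemma~\ref{l.refine} alternately to the maps and to their inverses. The estimates survive further refinement, so we get successive refinements $(A_n,B_n)$ with
$$\|B_n-A_n\|\le\tfrac1n,\quad \|B_n^{-1}-A_n^{-1}\|\le\tfrac1n,\quad \rho_-(A_n)\ge a-\tfrac1n,\quad\rho_+(B_n)\le b+\tfrac1n .$$
The sequences $(A_n)$ and $(B_n)$ converge uniformly to the same map $F$, and their inverses converge uniformly too. Hence $F$ is a homeomorphism of type $1$. From $A_n\le F\le B_n$ we get $a\le\rho_-(F)$ and $\rho_+(F)\le b$. If we had $\rho_+(F)<b$, then (\ref{e.open}) would give $\rho_+(B_n)<b$ for large $n$, which is impossible for a bracket. Likewise $\rho_-(F)=a$. Thus $\rho(F)=w+[a,b]e$, and the existence part of Theorem~\ref{t.segment} is proved.

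\section{Semi-rational lines}\label{s.semi}

We must now exclude the segments that lie on a semi-rational line and have no rational end-point. By the first part of the theorem of Le Calvez and Tal, we may assume that the segment contains no rational point. The second part does not apply to segments, so the heights have to be found in another way. We denote by $(e_1,e_2)$ the standard basis and by $\pi_1$ the first coordinate.

\subsection{The homotopy class of the relative path}

\begin{prop}\label{p.column}
Assume that $\rho(F)=[v,w]\subset\{\alpha\}\times\R$, with $\alpha$ irrational and $v-w$ a positive multiple of $e_2$. Let $\mu,\nu$ be invariant measures carried by $X_v,X_w$. For almost every $(x,y)$ there is an integer $j$ such that $I(x,y+ie_1)$ equals $\frac12$ for all integers $i<j$ and $-\frac12$ for all integers $i>j$.
\end{prop}

Let $\Omega=\R^2\setminus\Z^2$. A \emph{column} is a line $\{i\}\times\R$ with $i\in\Z$.

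\begin{lemm}\label{l.block}
Under these hypotheses, let $k\ge1$. Every relative path $z$ is homotopic in $\Omega$, by a homotopy that moves points a bounded distance, to a path $z'$ that meets at most one column during each interval $[nk,(n+1)k]$, $n\in\Z$.
\end{lemm}

\begin{proof}
We first find a vertical curve disjoint from its image under $f^k$ (compare \cite{Kw02,KK}). Let $u=\frac1N\sum_{0\le i<N}\pi_1F^{ik}$. For large $N$, the function $u\circ F^k-u$ is uniformly close to $k\alpha$, and so avoids $\Z$. This persists when we smooth the periodic function $u-\pi_1$. A regular level set of the induced map $\T^2\to\R/\Z$ has a component $\gamma$ homotopic to a vertical circle, and $f^k(\gamma)\cap\gamma=\emptyset$.

Choose $\Psi\in\cH$ whose projection sends $\gamma$ and $f^k(\gamma)$ to the circles $\{x_1=0\}$ and $\{x_1=1/2\}$. Up to composition with a translation, $\Psi F^k\Psi^{-1}$ preserves every column. An element of $\cH$ that preserves every column is isotopic to the identity among such elements: first make it the identity on the columns, then observe that it induces an untwisted homeomorphism of a closed annulus. So there is a path $(E_t)_{t\in[0,k]}$ in $\cH$, from $\Id$ to $\Psi F^k\Psi^{-1}$, made of column-preserving maps followed by translations. For any points $\xi,\xi'$, the number $\pi_1(E_t\xi-E_t\xi')$ stays at distance less than $1$ from the integer $\lfloor\xi_1\rfloor-\lfloor\xi'_1\rfloor$.

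Let $(\Psi_s)_{s\in[0,1]}$ join $\Id$ to $\Psi$ in $\cH$. As $\cH$ is simply connected, there is a continuous family $K_{s,t}\in\cH$ on $[0,1]\times[0,k]$ with
$$K_{0,t}=F_t,\qquad K_{1,t}=E_t\Psi,\qquad K_{s,0}=\Psi_s,\qquad K_{s,k}=\Psi_sF^k .$$
Extend it by $K_{s,t+k}=K_{s,t}F^k$. Then $K_{s,t}(x)-K_{s,t}(y)$ is the required homotopy.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.column}]
The universal cover of $\Omega$ is tiled by the lifts of the unit squares of the grid, without their vertices. The dual graph is a locally finite tree. Since $z$ is proper, a lift $\tilde z$ converges to an end of this tree as $t\to\pm\infty$. The two ends are distinct: the second coordinate of $z(t)$ tends to $\pm\infty$ with $t$, so only finitely many sides of tiles are met at both positive and negative times.

Call \emph{doors} the sides crossed by the geodesic of the tree that joins these ends. They are the sides that separate $\tilde z(-t)$ from $\tilde z(t)$ for all large $t$, and $\tilde z$ first meets them in their order along the geodesic. A homotopy as in Lemma~\ref{l.block} changes neither the doors nor their order.

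We claim that, for almost every $(x,y)$, all vertical doors lie over the same column. Let $Z_N$ be the set of pairs having two vertical doors, over distinct columns, which $\tilde z$ meets only at times in $(-N,N)$. This is a Borel set, invariant under $\Z^2\times\Z^2$. Suppose that it has positive measure. By Birkhoff's theorem, the orbit of some pair $(x,y)$ under $F\times F$ visits it with positive frequency. Select visits at least $2N$ apart. We find $\delta>0$ such that, for every large $n$, this pair has doors
$$a_1,b_1,\dots,a_m,b_m,\qquad m\ge\delta n,$$
in this order, all met during $[-N,n+N]$, with $a_i$ and $b_i$ over distinct columns.

Take $k>4/\delta$ and $z'$ as in Lemma~\ref{l.block}. Since $z(t)/t$ and $z'(t)/t$ have the same non-zero limit, for large $n$ the lift of $z'$ meets these doors only during $[-2n,2n]$. There is a multiple of $k$ strictly between its first visit to $a_i$ and its first visit to $b_i$. Hence $\delta n\le4n/k+1$, which fails for large $n$. This proves the claim.

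So for almost every pair, the tiles along the geodesic project into a strip $[j-1,j+1]\times\R$, and all vertical doors lie over the column $\{j\}\times\R$. There are times $s\to-\infty$ and $t\to+\infty$ at which $\tilde z$ is on a door. For these, $z|_{[s,t]}$ is homotopic in $\Omega$, with fixed end-points, to a path in $(j-1,j+1)\times\R$. Its angular variation around $ie_1$ tends to $\frac12$ if $i<j$, and to $-\frac12$ if $i>j$.
\end{proof}

\subsection{Change of coordinates}

The next lemma replaces $\Z^2$ by another subgroup of $G$. The construction is due to Kwapisz (\cite{Kw02}, see also \cite{BCL}); Appendix~\ref{a.lattice} proves the version we need.

\begin{lemm}\label{l.lattice}
Assume that $\rho(F)=[v,w]$, with $v\ne w$, lies on a semi-rational line and contains no rational point. Let $g_2$ generate $\ker h$, and let $g_1\in G\setminus\ker h$. There exist $g_3\in G$ and a homeomorphism $\Phi$ of the plane such that:
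\begin{enumerate}
\item $\Phi$ conjugates $g_1,g_2$ to the translations by $e_1,e_2$;
\item the rotation set of $F'=\Phi g_3\Phi^{-1}$ is a vertical segment $[v',w']$ of positive length and irrational abscissa;
\item $\Phi$ sends $X_v,X_w$ into the sets $X_{v'},X_{w'}$ of $F'$;
\item if $g_2=(e_2,0)$, then $v'-w'$ is a positive multiple of $v-w$.
\end{enumerate}
\end{lemm}

By a first application of this lemma, it is enough to derive a contradiction from the hypotheses of Proposition~\ref{p.column}. We assume them from now on, with $\mu$ and $\nu$ ergodic. We take $\lambda=\pi_1$, so that $h(p,q)=p_1+q\alpha$.

\begin{lemm}\label{l.allg}
Let $g\in G$ with $h(g)>0$. For almost every $(x,y)$ there is an integer $j$ such that $I(x,g^iy)$ equals $\frac12$ for $i<j$ and $-\frac12$ for $i>j$.
\end{lemm}

\begin{proof}
Apply Lemma~\ref{l.lattice} with $g_1=g$ and $g_2=(e_2,0)$. Proposition~\ref{p.column} applies to $F'$, $\Phi_*\mu$ and $\Phi_*\nu$. So it suffices to show that the index $I'$ of $F'$ satisfies $I'(\Phi x,\Phi y)=I(x,y)$ almost everywhere.

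The map $\Phi$ commutes with the translation by $e_2$. It preserves each end of the cylinder $\R^2/\Z e_2$, because $h(g)>0$ implies $\pi_1(g^ix)\to+\infty$ as $i\to+\infty$. Thus it preserves the orientation. The group $\mathcal Z$ of orientation preserving homeomorphisms commuting with this translation is arcwise connected (see \cite{LR}, section 1.1).

For $\Psi\in\mathcal Z$ and $x\ne y$, let $a_\Psi(x,y)$ be the angular variation of $\Psi_t(x)-\Psi_t(y)$ along a path from $\Id$ to $\Psi$ in $\mathcal Z$. It does not depend on the path, since it is continuous in $(x,y)$, determined modulo $1$, and zero when $x=y+e_2$. It tends to zero when $|x-y|\to\infty$ with $x,y$ in a fixed vertical strip. By concatenation of paths, for $\gamma\in G$ we have
\begin{equation}\label{e.cocycle}
a_{\Phi\gamma\Phi^{-1}}(\Phi x,\Phi y)=a_\gamma(x,y)+a_\Phi(\gamma x,\gamma y)-a_\Phi(x,y).
\end{equation}

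Atkinson's theorem (\cite{At}) says that the Birkhoff sums of an integrable real function with zero mean, over an ergodic system, almost surely return infinitely often near zero. Apply it to the difference of the horizontal displacements for $F'\times F'$ and for its inverse, on each ergodic component. For almost every $(x,y)$ we obtain sequences $\gamma_n^\pm\in G$ with two properties. First, $\Phi\gamma_n^\pm\Phi^{-1}$ is an integer translation composed with a power of $F'$ whose exponent tends to $\pm\infty$. Second, the points $\Phi\gamma_n^\pm x$ and $\Phi\gamma_n^\pm y$ stay in a vertical strip.

On this strip $\Phi^{-1}-\Id$ is bounded. So $\gamma_n^\pm x$ and $\gamma_n^\pm y$ also stay in a vertical strip, and the second coordinate of their difference tends to $\pm\infty$. It follows that the exponent of $F$ in $\gamma_n^\pm$ tends to $\pm\infty$. Subtracting (\ref{e.cocycle}) for $\gamma_n^-$ from (\ref{e.cocycle}) for $\gamma_n^+$ and passing to the limit gives $I'(\Phi x,\Phi y)=I(x,y)$.
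\end{proof}

\subsection{End of the proof of Theorem~\ref{t.segment}}

As $G$ is countable, Lemma~\ref{l.allg} has the following consequences for almost every $(x,y)$. The function $\gamma\mapsto I(x,\gamma y)$ takes both values $\pm\frac12$. And whenever $h(\gamma)<h(\gamma')$, we have $I(x,\gamma y)=\frac12$ or $I(x,\gamma'y)=-\frac12$. Therefore
$$\Delta(x,y)=\inf\{h(\gamma): I(x,\gamma y)\neq\tfrac12\}$$
is finite, and $I(x,y)$ equals $\frac12$ if $\Delta(x,y)>0$ and $-\frac12$ if $\Delta(x,y)<0$. Furthermore
$$\Delta(gx,g'y)=\Delta(x,y)+h(g)-h(g').$$
For typical $x_0$ and $y_0$, the functions $H=\Delta(\cdot,y_0)$ and $H'=-\Delta(x_0,\cdot)$ are thus heights for $\mu$ and $\nu$. The function $\Delta(x,y)-H(x)+H'(y)$ is invariant under $G\times G$, so by ergodicity of $\mu$ and $\nu$ it is constant almost everywhere. After adding this constant to $H$, the heights $H,H'$ govern the index.

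Modulo $1$, each height defines a measurable semi-conjugacy from $f$ to the circle rotation of angle $\alpha$, which is uniquely ergodic. So $H_*\mu$ and $H'_*\nu$ are absolutely continuous. This contradicts Lemma~\ref{l.singular}. \qed

\appendix

\section{Thin Denjoy foliations}\label{a.denjoy}

\begin{proof}[Proof of Lemma~\ref{l.denjoy}]
If $\Z^3\cap\ker\ell$ has rank two, take $\omega=\ell$ and $\Lambda=\ker\ell+\Z^3$. Otherwise, after a change of coordinates in $GL_3(\Z)$ and multiplication by a positive constant, we have $\ell(s,\tau,u)=s-\beta\tau$ with $\beta$ irrational.

Let $l_n$, $n\in\Z$, be proportional to $(|n|+N)^{-5}$, with sum $1$. Denjoy's construction (see \cite{Her}, chapter X) gives a $C^1$ circle diffeomorphism, with a lift $d$ of rotation number $\beta$, whose minimal Cantor set has gaps of lengths $l_n$. Moreover $\sup|d'-1|=O(\sup_n|l_{n+1}/l_n-1|)$. The periodic function $\epsilon(s)=d(s)-s-\beta$ vanishes somewhere, so it is $C^1$-small when $N$ is large.

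Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. The curves
$$s=s_0+\beta\tau+\chi(\tau)\epsilon(s_0),\qquad 0\le\tau\le1,$$
foliate $\R\times[0,1]$. Their slope $b(s,\tau)=\beta+\chi'(\tau)\epsilon(s_0)$ extends to a $\Z^2$-periodic $C^1$ function, uniformly close to $\beta$. Let $\omega=ds-b\,d\tau$. Its leaves are the surfaces $s=\bar s(\tau)$ with $\bar s'=b(\bar s,\tau)$, and its holonomy from $\tau=0$ to $\tau=1$ is $d$. Let $\Lambda$ be the union of the leaves through the lifted Cantor set. Points 1 and 2 are clear.

Since $|d^n(s)-s-n\beta|<1$, the oscillation of $\ell$ on a leaf is uniformly bounded. Along a path with $\omega(\dot\gamma)\le0$ that starts on the leaf $\bar s$, the quantity $\delta=s-\bar s(\tau)$ satisfies $\dot\delta\le \mathrm{Lip}(b)\,|\dot\tau|\,|\delta|$. By Gr\"onwall's lemma it stays non-positive. This gives point 3.

Finally, removing the gaps with $|n|\le k$ from the circle leaves $2k+1$ intervals of total length $O(k^{-4})$. Taking $k\approx r^{-1/5}$, we cover the Cantor set by $O(r^{-1/5})$ intervals of length $r$. The holonomy over a bounded range of $\tau$ is Lipschitz, and point 4 follows.
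\end{proof}

\section{Change of lattice}\label{a.lattice}

\begin{proof}[Proof of Lemma~\ref{l.lattice}]
Extend $h$ linearly to $\R^3$, and write $\hat u=(-u,1)$ for $u\in\R^2$. For $u\in[v,w]$, the vector $\hat u$ lies in $\ker h$, but not in $\R g_2$ since $u$ is not rational. The plane $Q=\R g_1+\R g_2$ meets $\ker h$ along $\R g_2$, so all these vectors lie strictly on one side of $Q$. Choose $g_3\in G$ strictly on that side. For $u$ near $[v,w]$, write
$$\hat u=\tau(u)\,(g_3-u_1'g_1-u_2'g_2),\qquad\tau(u)>0 .$$
The map $\Theta:u\mapsto u'$ is an injective projective map; let $v'=\Theta(v)$ and $w'=\Theta(w)$. Applying $h$ gives $u_1'=h(g_3)/h(g_1)$ on $[v,w]$. This number is irrational, because $G\cap\ker h=\Z g_2$. If $g_2=(e_2,0)$, then $\hat v-\hat w\in\R g_2$, so $\tau(v)=\tau(w)$ and $v'-w'=(v-w)/\tau(v)$. This is point 4.

For $g=(p,q)\in G$, the vector $gx-x$ is within $o(|g|)$ of $p+q\rho(F)$, uniformly in $x$. For $g\in Q$, compactness and homogeneity show that this set is at distance at least $\delta|g|$ from the origin, for some $\delta>0$. Hence $\Z g_1+\Z g_2$ acts properly discontinuously, and freely since it has no torsion. The quotient is an orientable surface with fundamental group $\Z^2$, that is, a torus. This gives $\Phi$ as in point 1, and then $F'\in\cH$.

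Let $x$ range over a compact set and let $|n|\to\infty$. Choose $k\in\Z^2$ with $F'^n(\Phi x)-\Phi x-k\in[0,1)^2$, and put
$$g=ng_3-k_1g_1-k_2g_2=(p,q).$$
Then $\Phi(gx)-\Phi(x)$ is bounded, hence so is $gx-x=F^q(x)-x+p$. Since $|g|\to\infty$, this forces $|q|\to\infty$, and $-p/q$ differs from $(F^q(x)-x)/q$ by $O(1/|q|)$. On the other hand $k/n=\Theta(-p/q)$. This proves point 3 and the inclusion $\rho(F')\subset[v',w']$. As $X_v$ and $X_w$ are non-empty, the inclusion is an equality.
\end{proof}

\end{document}
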